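\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{remark}
\newtheorem*{examples}{\bf Examples}
\theoremstyle{plain}
\newtheorem*{theorem}{\bf Theorem}
\newtheorem*{corollary}{\bf Corollary}
\newtheorem{lemma}{\bf Lemma}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\cC{{\mathcal C}}
\def\w{{\bf w}}
\def\eps{\varepsilon}
\def\Tb{T_{\rm bif}}
\def\Per{{\rm Per}}
\def\Crit{{\rm Crit}}
\def\Jac{{\rm Jac}\,}

\title{Endomorphisms of projective spaces, multipliers and equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In any algebraic family of endomorphisms of $\P^k$, we prove that the parameters having $p$ cycles of period $n$ with prescribed eigenvalues $w_1,\dots,w_p$ equidistribute towards the $p$-th power of the bifurcation current. No value of the $w_i$ is excluded and no average is taken. The $w_i$ may vary with $n$, provided their growth rate is less than the smallest Lyapunov exponent. In particular, in every dimension, the bifurcation measure of the moduli space is the limit distribution of maps defined by critical cycles.
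\end{abstract}

\maketitle

\section*{Introduction}

Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of endomorphisms of $\P^k$ of degree $d\geq2$. Write $\mu_\lambda$ for the equilibrium measure of $f_\lambda$, $L(\lambda)$ for the sum of its Lyapunov exponents and $\chi(\lambda)$ for the smallest one. Then $\chi\geq\frac12\log d$ \cite{BD1}, the function $L$ is continuous and plurisubharmonic (psh), and $\chi$ is lower semicontinuous because $L-\chi$ is psh \cite{Pham,DS}. The bifurcation current is
\[\Tb:=dd^cL,\qquad\text{where } dd^c\log|z|=\delta_0 .\]
Its support is the bifurcation locus \cite{DeM,BBD}. The question is whether the parameters having a cycle of period $n$ with a given multiplier $w$ are distributed according to $\Tb$ as $n\to\infty$.

For $k=1$, the first result is due to Levin \cite{Levin}. Bassanelli and Berteloot \cite{BB2,BB3} gave a positive answer when $|w|<1$, after averaging over a circle of multipliers, and for polynomials when $|w|=1$. Buff and Gauthier \cite{BG} settled the quadratic family, even for multipliers moving with $n$. Their work was extended to polynomials of higher degree by Gauthier \cite{G} for fixed multipliers and by Okuyama \cite{O} for moving ones. Gauthier, Okuyama and Vigny \cite{GOV} treated several cycles at once, for multipliers which are attracting, averaged or generic. A positive answer is expected for all $w$ and all families of rational maps \cite{Du1}.

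Our main concern is the case $k\geq2$. There, the approximation of $L$ by periodic points \cite{BDM} yields statements which are averaged, or valid outside a polar set of values (see \cite{AB}). As far as we know, nothing has been proved for one prescribed value, not even for $w=0$. The proof in \cite{BG} uses that the boundaries of the interior components of the Mandelbrot set are negligible, and it has no analogue here: the bifurcation locus can have interior points \cite{BT,Du2}. Moreover, postcritically finite maps, which equidistribute towards the bifurcation measure when $k=1$, are not Zariski dense when $k\geq2$ \cite{GTV}. One would like to know which maps take their place.

\medskip

Let $1\leq p\leq\dim\Lambda$ and $\w=(w_1,\dots,w_p)\in\C^p$. Define $Z_n(\w)\subset\Lambda\times(\P^k)^p$ by the equations
\[f_\lambda^n(z_i)=z_i\quad\text{and}\quad \det\bigl(Df_\lambda^n(z_i)-w_i\bigr)=0,\qquad 1\leq i\leq p.\]
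Locally, these are $(k+1)p$ equations. We keep, with their multiplicities, the irreducible components which have the expected dimension $\dim\Lambda-p$ and whose generic point consists of $p$ distinct cycles of exact period $n$. We push them forward to $\Lambda$ and divide by $n^p$, the number of ways of marking a point on each cycle. The resulting current of bidegree $(p,p)$ is denoted by $[\Per_n(\w)]$.

We call the family \emph{algebraic} if $\Lambda$ is a smooth affine variety and $\lambda\mapsto f_\lambda$ is a morphism. Weak convergence being local, the quasi-projective case reduces to this one.

\begin{theorem}
Let $(f_\lambda)_{\lambda\in\Lambda}$ be an algebraic family of endomorphisms of $\P^k$ and let $1\leq p\leq\dim\Lambda$. Let $(\w_n)$ be a sequence in $\C^p$ such that
\[\ell:=\limsup_{n\to\infty}\frac1n\log^+\|\w_n\|\]
satisfies $\ell<\chi$ on the support of $\Tb^p$. Then
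\[\nu_n:=\frac1{d^{kpn}}[\Per_n(\w_n)]\longrightarrow \Tb^p .\]
If $p=\dim\Lambda$, the total masses converge as well.
\end{theorem}

\begin{examples}
The hypothesis holds whenever $\ell<\frac12\log d$, hence for every constant sequence. The value $w_i=0$ corresponds to a cycle through the critical set, and $|w_i|=1$ to a cycle with a neutral direction.

For $z^2+c$, we have $\chi=\log2$ on the boundary of the Mandelbrot set, so the hypothesis reads $\ell<\log 2$. By \cite{BG}, the conclusion fails for every growth rate $\ell>\log2$. The threshold in the Theorem therefore cannot be raised.
\end{examples}

Now let $\Lambda$ be the space of all endomorphisms of $\P^k$ of degree $d$, and let $N:=(k+1)\binom{d+k}{k}-(k+1)^2$ be the dimension of the moduli space. All conjugacy classes have codimension $N$ \cite{Levy}. For $p=N$, the components of $\Per_n(\w)$ are thus conjugacy classes, and $\Tb^N$ is the pull-back of the bifurcation measure. For $k\geq2$, its support has non-empty interior \cite{GTV}. We obtain the following.

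\begin{corollary}
For every $\w\in\C^N$, the isolated conjugacy classes of maps having $N$ distinct cycles of period $n$ with eigenvalues $w_1,\dots,w_N$ equidistribute towards the bifurcation measure. If $k\geq2$, their union over $n$ is dense in a non-empty open set of the moduli space, hence Zariski dense.
\end{corollary}

For $\w=0$ these classes are defined over $\overline{\mathbb Q}$ by $N$ critical cycles, and they are a natural substitute for postcritically finite maps.

The Theorem gives no speed of convergence and leaves aside the growth rates $\ell\geq\chi$. For non-algebraic families we only prove a lower bound (Lemma \ref{lem:lower}).

\medskip

We do not try to bound potentials from below. Instead we construct enough solutions and then show that there is no room for others, as Briend and Duval did for periodic points \cite{BD1}. The solutions are close to parameters with a critical orbit that is long, expanding and almost closed, which is the picture behind McMullen's universality theorem \cite{McM}. Section 1 reduces the Theorem to a local lower bound and a global upper bound. The lower bound is prepared in Section 2 and proved in Section 3. The upper bound is proved in Section 4.

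\section{Strategy of the proof}

Both lemmas below concern the case $p=\dim\Lambda$, where $\nu_n$ is a discrete measure.

\begin{lemma}\label{lem:lower}
Let $(f_\lambda)$ be any holomorphic family with $\dim\Lambda=p$. If $\varphi\geq0$ is smooth with compact support in the open set $\{\chi>\ell\}$, then
\[\liminf_{n\to\infty}\int\varphi\,d\nu_n\geq\int\varphi\,\Tb^p.\]
\end{lemma}

\begin{lemma}\label{lem:upper}
Let $(f_\lambda)$ be an algebraic family with $\dim\Lambda=p$. Then $\Tb^p$ has finite mass and, for any sequence $(\w_n)$,
\[\nu_n(\Lambda)\leq\int_\Lambda \Tb^p+O(1/n).\]
\end{lemma}

Let us deduce the Theorem. First, assume $p=\dim\Lambda$, and let $\nu$ be a limit value of $(\nu_n)$. Since $\Tb^p$ is carried by $\{\chi>\ell\}$, Lemma \ref{lem:lower} gives $\nu\geq\Tb^p$. Lemma \ref{lem:upper} then forces $\nu=\Tb^p$, as well as the convergence of the masses.

Next, assume $m:=\dim\Lambda>p$. Embed $\Lambda$ in an affine space and let $P:\Lambda\to\C^{m-p}$ be a dominant linear projection. For almost every $y$, the fibre $P^{-1}(y)$ is a smooth affine variety of dimension $p$, and the slices of $\Tb^p$ and of all the $\nu_n$ are the corresponding measures for the restricted family. Indeed, a generic fibre meets the components of $Z_n(\w_n)$ of the expected dimension transversally at generic points, and it has no isolated intersection with the other components. By the first case, the slices converge. For each $n$ their mass is the same for all generic $y$, so it is bounded independently of $n$ and $y$. Dominated convergence gives $\nu_n\wedge P^*{\rm vol}\to \Tb^p\wedge P^*{\rm vol}$. Every test form of bidegree $(m-p,m-p)$ is a finite sum of forms $\varphi\,P^*{\rm vol}$, so $\nu_n\to\Tb^p$.

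\section{Orbits starting on the critical set}

Lemma \ref{lem:lower} is local. In this section and the next, $\Lambda$ is a ball in $\C^p$ with Euclidean form $\beta$, and the family has a holomorphic lift $\tilde f_\lambda$ to $\C^{k+1}$ over a neighbourhood of $\overline\Lambda$. Set
\[Y:=(\P^k)^p,\quad M:=kp,\quad F_\lambda:=f_\lambda\times\dots\times f_\lambda,\quad F(\lambda,z):=(\lambda,F_\lambda(z)),\]
and let $\pi:\Lambda\times Y\to\Lambda$ be the projection. The smallest singular value of a linear map is denoted by $\sigma(\cdot)$.

Let $\omega$ be the sum of the Fubini--Study forms of the factors, rescaled so that $\int_Y\omega^M=1$. On $\Lambda\times Y$ we have
\[\omega_t:=d^{-t}(F^t)^*\omega=\omega+dd^cu_t,\qquad \|u_t-u_\infty\|_\infty=O(d^{-t}).\]
The current $\omega_\infty:=\omega+dd^cu_\infty$ is the fibred Green current, and $\omega_\infty^M$ restricts to $\mu_\lambda^{\otimes p}$ on the fibres. On an analytic set of dimension $M$, the products of $M$ currents chosen among $\beta$ and the $\omega_t$ have locally uniformly bounded mass (Chern--Levine--Nirenberg). On such a set, for $\zeta$ with compact support,
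\begin{equation}\label{eq:stokes}
\int\zeta\,(\omega_t^M-\omega_{t'}^M)=\int(u_t-u_{t'})\,dd^c\zeta\wedge\sum_{a=0}^{M-1}\omega_t^a\wedge\omega_{t'}^{M-1-a}.
\end{equation}

For $j\geq1$, let $\cC_j$ be the intersection, with multiplicities, of the $p$ divisors $\{\Jac f_\lambda^j(z_i)=0\}$. It has pure dimension $M$. Set $Q_j:=[\cC_j]\wedge\omega_\infty^M$. This measure does not charge nowhere dense analytic subsets of $\cC_j$. We have
\begin{equation}\label{eq:Q}
Q_j=\sum_{0\leq q_1,\dots,q_p<j}d^{-k(q_1+\dots+q_p)}\,(f^{q_1}\times\dots\times f^{q_p})^*Q_1
\quad\text{and}\quad \pi_*Q_j=j^p\,\Tb^p.
\end{equation}
The first formula comes from the chain rule and the invariance of the Green currents, and it reduces the second to $j=1$. For $p=j=1$, the second is the formula of \cite{BB1}: one has $\pi_*([\cC_1]\wedge\omega_t^k)=dd^cL_t$, with $L_t$ continuous and converging locally uniformly to $L$. For general $p$, Fubini's theorem gives $\pi_*([\cC_1]\wedge\omega_t^M)=(dd^cL_t)^p$ outside a proper analytic set, which neither side charges, and we let $t\to\infty$ (see also \cite{GTV}).

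Our first estimate gives expansion, both in the dynamical space and along $\cC_j$. It is an area argument in the spirit of \cite{BD1} and \cite{DGV}.

\begin{lemma}\label{lem:exp}
Let $V$ be a Hermitian manifold of dimension $M$, let $\gamma:V\to\Lambda\times Y$ be holomorphic, and let $\Xi_t:V\to Y$ be the second component of $F^t\circ\gamma$. For every compact set $K\subset V$,
\[(\gamma^*\omega_\infty)^M\bigl(K\cap\{\sigma(D\Xi_t)\leq d^{t/4}\}\bigr)=O(1/t).\]
In particular $\mu_\lambda^{\otimes p}\{\sigma(DF_\lambda^t)\leq d^{t/4}\}=O(1/t)$, and this bound is uniform in $\lambda$.
\end{lemma}

\begin{proof}
We work in a coordinate ball, with Euclidean form $\beta_0$ and a cut-off function $\zeta\geq 0$. There $\gamma^*\omega_t=dd^cv_t$, where the $v_t$ are psh, uniformly bounded, and satisfy $\|v_t-v_\infty\|_\infty=O(d^{-t})$. Put $\alpha:=\Xi_t^*\omega=d^t dd^cv_t$ and
\[\mathcal A:=\frac12\log\frac{\alpha^M}{\beta_0^M},\qquad
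\mathcal B:=\frac12\log\Bigl(1+\frac{\alpha^{M-1}\wedge\beta_0}{\beta_0^M}\Bigr).\]
These are logarithms of norms of holomorphic sections of Hermitian bundles pulled back from $Y$ by $\Xi_t$. So they become psh after adding $c\,d^tv_t$, for a constant $c$ depending only on $Y$. They are bounded above by $O(t)$, and $\mathcal B\geq0$.

Where $\sigma(D\Xi_t)\leq d^{t/4}$, we have $\mathcal A\leq\mathcal B+a$ with $a=\frac t4\log d+O(1)$. Set $b:=\frac t8\log d$ and
\[\theta:=\max(\mathcal A,\mathcal B+a+b)-\max(\mathcal A,\mathcal B+a).\]
Then $0\leq\theta\leq b$, and $\theta=b$ on the set under study. Where $\theta>0$, we have $\alpha^M\leq Cd^{3t/4}(\beta_0^M+\alpha^{M-1}\wedge\beta_0)$. Hence
\[\int\zeta\theta\,(dd^cv_t)^M=O(b\,d^{-t/4}).\]
Moreover, $\theta$ is a difference of continuous psh functions bounded by $O(d^t)$. The same holds for $\zeta\theta$, because $2vv'=(v+v')^2-v^2-v'^2$ and the square of a non-negative psh function is psh. Integrating by parts as in \eqref{eq:stokes}, we see that replacing $v_t$ by $v_\infty$ changes the last integral by $O(d^{-t}\cdot d^t)=O(1)$. The measure of our set is therefore $O(1/b)$. All the constants are uniform when $\gamma$ is the inclusion of a fibre.
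\end{proof}

The second estimate says that an orbit forgets that it started on $\cC_j$. It localizes the convergence of the normalized postcritical currents to $\pi^*\Tb$ (compare \cite{BBD}). For a function $\psi$ and an $(M,M)$-form $\Omega$ on $\Lambda\times Y$, we write
\[\bar\psi(\lambda):=\int_Y\psi(\lambda,\cdot)\,d\mu_\lambda^{\otimes p},\qquad \bar\Omega(\lambda):=\int_{\{\lambda\}\times Y}\Omega.\]

\begin{lemma}\label{lem:mix}
Fix $j$ and a smooth function $\zeta$ with compact support in $\Lambda\times Y$. For all smooth $\Omega$ and $\psi$,
\begin{align}
d^{-Mt}\int_{\cC_j}\zeta\,(F^t)^*\Omega&=\int\zeta\,\bar\Omega\,dQ_j+O\bigl(\|\Omega\|_{C^2}\,d^{-t/2}\bigr),\label{eq:mix1}\\
\int_{\cC_j}\zeta\,(\psi\circ F^t)\,\omega_n^M&=\int\zeta\,\bar\psi\,dQ_j+O\bigl(\|\psi\|_{C^2}\,d^{-t^{3/4}}\bigr),\label{eq:mix2}
\end{align}
where \eqref{eq:mix2} holds uniformly for $t+t^{3/4}\leq n\leq\infty$.
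\end{lemma}

\begin{proof}
Solving the Poisson equation on each fibre, we write
\[\Omega=\bar\Omega\,\omega^M+dd^c(\phi\,\omega^{M-1})+\Omega',\]
where $\Omega'$ vanishes on the fibres and $\|\phi\|_{C^2}+\|\Omega'\|_{C^0}\leq C\|\Omega\|_{C^2}$. By \eqref{eq:stokes}, the first term contributes $\int\zeta\,\bar\Omega\,dQ_j+O(\|\Omega\|_{C^2}d^{-t})$. The second contributes
\[d^{-t}\int_{\cC_j}(\phi\circ F^t)\,dd^c\zeta\wedge\omega_t^{M-1}=O(\|\Omega\|_{C^2}d^{-t}).\]
Each monomial of $\Omega'$ contains a factor $d\lambda_i$ or $d\bar\lambda_i$. So the norm of $\Omega'$ for the metric $\omega+d^t\beta$ is $O(\|\Omega\|_{C^2}d^{-t/2})$. The pull-back of this metric by $F^t$ is $d^t(\omega_t+\beta)$. Hence, on $\cC_j$, the measure $d^{-Mt}|(F^t)^*\Omega'|$ is bounded by $C\|\Omega\|_{C^2}d^{-t/2}(\omega_t+\beta)^M$. This proves \eqref{eq:mix1}.

Let $h:=\lfloor t^{3/4}\rfloor$. The form $dd^c(\zeta\cdot\psi\circ F^t)$ is bounded by $C\|\psi\|_{C^2}d^t(\omega_t+\omega+\beta)$. By \eqref{eq:stokes}, we may replace $\omega_n$ by $\omega_{t+h}$ in \eqref{eq:mix2}, with an error $O(\|\psi\|_{C^2}d^{-h})$. We then apply \eqref{eq:mix1} to $\Omega:=\psi\,\omega_h^M$, which satisfies $\|\Omega\|_{C^2}\leq e^{O(h)}\|\psi\|_{C^2}$ and $\bar\Omega=\bar\psi+O(\|\psi\|_{C^2}d^{-h})$.
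\end{proof}

We now cut orbits into \emph{windows} $[t_s,t_{s+1}]$, where $t_s:=s^3$, of length $m_s:=t_{s+1}-t_s\sim3s^2$. For $x=(\lambda,z)$, set
\[\sigma_s(x):=\sigma\bigl(DF_\lambda^{m_s}(F_\lambda^{t_s}(z))\bigr).\]
The function $\sigma(DF^m_\lambda)$ is $e^{O(m)}$-Lipschitz on $\Lambda\times Y$. So, for $\theta\geq\frac12$, there is a cut-off function of $C^2$ norm $e^{O(m)}$ which equals $1$ where $\sigma(DF^m_\lambda)\leq\theta$ and vanishes where $\sigma(DF^m_\lambda)\geq2\theta$. Since $t_s^{3/4}=s^{9/4}$ is much larger than $m_s$, \eqref{eq:mix2} gives
\begin{equation}\label{eq:window}
\int_{\cC_j\cap\{\sigma_s\leq\theta\}}\varphi\,\omega_n^M\leq
j^p\int\varphi(\lambda)\,\mu_\lambda^{\otimes p}\{\sigma(DF_\lambda^{m_s})\leq2\theta\}\,\Tb^p+O(s^{-2}),
\end{equation}
uniformly for $\theta\geq\frac12$ and $t_s+t_s^{3/4}\leq n\leq\infty$. Here $\varphi$ is as in Lemma \ref{lem:lower}.

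We say that the window $s$ is \emph{bad} for $x$ if $\sigma_s(x)\leq\frac12d^{m_s/4}$. By Lemma \ref{lem:exp},
\begin{equation}\label{eq:bad}
\int_{\cC_j\cap\{s\text{ is bad}\}}\varphi\,\omega_n^M=O(s^{-2}).
\end{equation}

Relations between components of the critical set may persist in the family. The next lemma shows that they are harmless when $j$ is large.

\begin{lemma}\label{lem:reg}
Fix $q_0$ and set $P_\lambda:=\bigcup_{q\leq q_0}f_\lambda^q(\Crit f_\lambda)$. Let $E_j$ be the set of points $(\lambda,z)$ such that, for some $i$, either $z_i\in P_\lambda$ or $f_\lambda^q(z_i)\in\Crit f_\lambda$ for some $q\geq j$. Then $\int_{E_j}\varphi\,dQ_j=o(j^p)$.
\end{lemma}

\begin{proof}
By \eqref{eq:bad} with $n=\infty$ and the Borel--Cantelli lemma, $\varphi Q_1$-almost every $(\lambda,z)$ has finitely many bad windows. So the orbit of each $z_i$ meets $\Crit f_\lambda$ only finitely many times.

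There is a proper totally invariant algebraic set $\mathcal E_\lambda\subset\P^k$ such that $d^{-kq}(f_\lambda^q)^*\delta_y\to\mu_\lambda$ for all $y\notin\mathcal E_\lambda$ \cite{BD2,DS}. Each component of $\mathcal E_\lambda$ is totally invariant under an iterate of $f_\lambda$. That iterate has smaller degree on the component than on $\P^k$, so it is ramified along it. Orbits in $\mathcal E_\lambda$ thus meet $\Crit f_\lambda$ infinitely often. Consequently $z_i\notin\mathcal E_\lambda$ almost everywhere. As $P_\lambda$ is closed and $\mu_\lambda(P_\lambda)=0$, we get $d^{-kq}\bigl((f_\lambda^q)^*\delta_{z_i}\bigr)(P_\lambda)\to0$ almost everywhere.

By dominated convergence, the term of index $(q_1,\dots,q_p)$ in \eqref{eq:Q} gives $E_j$ a mass which tends to $0$ when all the $q_i$ and all the $j-q_i$ tend to infinity. Since all the terms have the same bounded mass, the lemma follows by summation.
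\end{proof}

\section{Closing the orbits}

This section is devoted to Lemma \ref{lem:lower}. Put $I:=\int\varphi\,\Tb^p$, and choose $\ell<\ell'<\ell''$ with $\ell''<\chi$ on the support of $\varphi$. We use two facts about inverse branches.

The first one is due to Briend and Duval \cite{BD2}; see \cite[\S1.4]{DS} for the version with balls. For each $\eps>0$ there is $q_0=q_0(\eps,k,d)$ with the following property. Every point outside $P_\lambda$ is the centre of a ball on which, for all large $m$, the map $f_\lambda^m$ has at least $(1-\eps)d^{km}$ inverse branches with images of diameter $O(d^{-m/2})$.

The second one is the inverse function theorem for $F^m$, whose $C^2$ norm is $e^{O(m)}$. There is $A>1$ such that the following holds for $\lambda$ near the support of $\varphi$.
\begin{itemize}
\item[$(*)$] If $x=(\lambda,z)$ and $\sigma:=\sigma(DF_\lambda^m(z))\geq1$, then $F^m$ has an inverse branch $(\lambda',y)\mapsto(\lambda',g(\lambda',y))$ on the ball of radius $A^{-m}$ about $F^m(x)$. Its image contains the ball of radius $A^{-2m}$ about $x$, and $\|D_yg\|\leq2/\sigma$, $\|D_\lambda g\|\leq A^m$.
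\end{itemize}

Fix $\eps>0$ and the corresponding $q_0$. By Lemma \ref{lem:reg}, fix $j$ such that $\int_{E_j}\varphi\,dQ_j\leq\eps j^p$, and write $\cC:=\cC_j$, $Q:=Q_j$. Below, the constant in $O(\eps)$ depends only on $p$ and $I$.

\medskip\noindent\emph{The end of the orbit.}
A \emph{box} $B\subset Y$ is a product of $p$ small balls of the same radius. Choose a smooth probability volume form $\tau_B$ supported in $B$. An inverse branch $g$ of $F_\lambda^m$ is \emph{admissible} if it is defined on the concentric box $4B$ and satisfies $\|Dg\|\leq d^{-m/3}$ there.

Set $\rho:=A^{-3m}$. Let $\psi_{B,m}$ be a cut-off function of $C^2$ norm $O(\rho^{-2})$ which equals $1$ at the points $(\lambda,g(a))$, with $g$ admissible and $a\in B$, and is supported in the $\rho$-neighbourhood of these points. Put
\[\Omega_{B,m}:=d^{-Mm}\,\psi_{B,m}\,(F^m)^*\tau_B .\]
Then $\|\Omega_{B,m}\|_{C^2}\leq e^{O(m)}$. Moreover $\bar\Omega_{B,m}(\lambda)$ is at most $1$, and at least $d^{-Mm}$ times the number of admissible branches.

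Cover $Y$ by finitely many boxes of radius $r$, take a subordinate partition of unity $(\eta_B)$, and set
\[b_r(\lambda,z):=\sum_B\eta_B(z)\liminf_{m\to\infty}\bar\Omega_{B,m}(\lambda)\in[0,1].\]
By the result of Briend and Duval and Cauchy's estimates, $\liminf_{r\to0}b_r\geq1-p\eps$ outside $E_j$. By Fatou's lemma, we may fix the covering so that
\begin{equation}\label{eq:br}
\int\varphi\,b_r\,dQ\geq(I-O(\eps))\,j^p .
\end{equation}

\medskip\noindent\emph{The beginning of the orbit.}
Let $\cC^\circ$ be the set of points of $\cC$ satisfying two conditions.
\begin{itemize}
\item Near the point, each $\Theta_i:=\Jac f_\lambda^j(z_i)$ is a unit times $\xi_i^{e_i}$, where $\xi_i(\lambda,z_i)$ is holomorphic and $\partial_{z_i}\xi_i\neq0$.
\item We have $f_\lambda^q(z_i)\neq z_{i'}$ for $i\neq i'$ and $0\leq q<j$.
\end{itemize}
Then $\cC^\circ$ is a manifold, along which $\cC$ has multiplicity $e:=e_1\cdots e_p$. Its complement is an analytic set, nowhere dense in each component of $\cC$, except in those where a relation $f_\lambda^q(z_i)=z_{i'}$ holds identically. On such a component the Green currents of two factors are proportional. As their $(k+1)$-st powers vanish, $Q=0$ there. So $\cC^\circ$ has full measure.

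Let $s_0$ be a large integer and $t:=t_{s_0}>j$. Let $\Xi_t:\cC^\circ\to Y$ be the second component of $F^t$. Consider the open set $U$ of points $x\in\cC^\circ$ such that $F^{t-j}$ is a local biholomorphism at $F^j(x)$ and $\sigma(D\Xi_t(x))>d^{t/4}$. By Lemma \ref{lem:exp} and the choice of $j$, the complement of $U$ has $\varphi Q$-mass at most $2\eps j^p$ if $s_0$ is large. Choose a smooth function $0\leq\kappa\leq1$ such that $K:=\cC\cap{\rm supp}\,\kappa$ is a compact subset of $U$ and $\int(1-\kappa)\varphi\,dQ\leq3\eps j^p$. Set $\zeta_B:=\kappa\,\varphi\,\eta_B$.

We shall increase $s_0$ a few more times, in a way which does not depend on $\kappa$ or $n$.

\medskip\noindent\emph{Good orbits.}
Let $n$ be large and let $S$ be the largest integer with $t_S\leq n-n^{4/5}$. From now on $m:=n-t_S\sim n^{4/5}$, so that $\rho=e^{-O(n^{4/5})}$ and $m_S=O(n^{2/3})$. Consider the measure
\[Q_{B,n}:=d^{-Mn}[\cC]\wedge(F^n)^*\tau_B\ \leq\ C_B\,[\cC]\wedge\omega_n^M .\]
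A point $x\in\cC\cap{\rm supp}\,\zeta_B$ with $F^n(x)\in\Lambda\times B$ is \emph{good} if
\begin{enumerate}
\item[(a)] $\psi_{B,m}(F^{t_S}(x))>0$,
\item[(b)] no window $s$ with $s_0\leq s<S$ is bad for $x$,
\item[(c)] $\prod_{s_0\leq s<S}\bigl(2/\sigma_s(x)\bigr)\leq e^{-n\ell'}$.
\end{enumerate}
We claim that
\begin{equation}\label{eq:good}
\liminf_{n\to\infty}\sum_B\int_{\rm good}\zeta_B\,dQ_{B,n}\geq(I-O(\eps))\,j^p .
\end{equation}

By \eqref{eq:mix1} applied at time $t_S$ to $\Omega_{B,m}$,
\[\int\zeta_B\,(\psi_{B,m}\circ F^{t_S})\,dQ_{B,n}=\int\zeta_B\,\bar\Omega_{B,m}\,dQ+o(1).\]
With \eqref{eq:br} and Fatou's lemma, this gives \eqref{eq:good} for the points satisfying (a). By \eqref{eq:bad}, imposing (b) costs at most $C\sum_BC_B\sum_{s\geq s_0}s^{-2}$, which is less than $\eps j^p$ for $s_0$ large.

Finally, call the window $s$ \emph{weak} if $\sigma_s\leq e^{m_s\ell''}$. Since $\ell''<\chi$, Oseledets' theorem and dominated convergence show that the right-hand side of \eqref{eq:window}, with $\theta=e^{m_s\ell''}$, tends to $0$ as $s\to\infty$. So the integral of the total length of the weak windows is $o(n)$. By Markov's inequality, this length is $o(n)$ outside a set of mass $o(1)$. Under (b), all the factors in (c) are at most $1$. The product is then at most $2^Se^{-\ell''(n-o(n))}$, which gives (c). The claim is proved.

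\medskip\noindent\emph{From good orbits to cycles.}
Let $x=(\lambda_0,z^0)$ be good, with $F^n(x)=(\lambda_0,a)$. In what follows, the constants depend neither on $x$ nor on $n$. Let $D$ be the ball of radius $\rho$ about $\lambda_0$, and let $z^q:=F_{\lambda_0}^q(z^0)$.

By (a) and $(*)$, an admissible branch for a nearby parameter extends to an inverse branch $g$ of $F^m$ on $D\times3B$. It satisfies $g(\lambda_0,a)=z^{t_S}$, $\|D_yg\|\leq2d^{-m/3}$ and $\|D_\lambda g\|\leq A^m$. Since $m\gg m_S$, its image lies within $\delta:=A^{-m_S}$ of $z^{t_S}$.

By (b) and $(*)$, each window $s_0\leq s<S$ has an inverse branch $g_s$ along the orbit, with $\|D_\lambda g_s\|\leq A^{m_s}$ and, for $s_0$ large,
\[\|D_yg_s\|\leq2/\sigma_s(x)\leq d^{-m_s/5}\leq\tfrac12 .\]
For $\lambda\in D$, it maps the $\delta$-ball about $z^{t_{s+1}}$ into the $\delta$-ball about $z^{t_s}$. The composition $G:=g_{s_0}\circ\dots\circ g_{S-1}\circ g$ is therefore an inverse branch of $F^{n-t}$ on $D\times3B$. It is a product of branches $G_i(\lambda,y_i)$. By (c) and the chain rule, for $s_0$ large and then $n$ large,
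\begin{equation}\label{eq:G}
\begin{gathered}
\|D_yG\|\leq e^{-n\ell'},\\
\|D_\lambda G\|\leq\sum_{s_0\leq s<S}A^{m_s}d^{-(t_s-t)/5}+A^md^{-(t_S-t)/5}\leq d^{t/5}.
\end{gathered}
\end{equation}

We use charts from a fixed finite atlas, with a single product chart on $3B$. Near $x$, define three maps with values in $\C^{M+p}$:
\begin{align*}
\Phi(\lambda,z)&:=\bigl(F_\lambda^t(z)-G(\lambda,a),\ \xi_1,\dots,\xi_p\bigr),\\
\Phi_0(\lambda,z)&:=\bigl(F_\lambda^t(z)-G(\lambda,a),\ \Theta_1,\dots,\Theta_p\bigr),\\
\Phi_1(\lambda,z)&:=\bigl(F_\lambda^t(z)-G(\lambda,z),\ \Theta'_1,\dots,\Theta'_p\bigr),
\end{align*}
where
\[\Theta_i':=\det\Bigl(Df_\lambda^j(z_i)-w_{n,i}\,\bigl(Df_\lambda^{t-j}(f_\lambda^j(z_i))\bigr)^{-1}D_yG_i(\lambda,z_i)\Bigr).\]
Near a zero of $\Phi_1$, the equation $F_\lambda^t(z)=G(\lambda,z)$ generates the same ideal as $F_\lambda^n(z)=z$. Modulo this ideal, $\Theta_i'$ is a unit times $\det(Df_\lambda^n(z_i)-w_{n,i})$. So the isolated zeros of $\Phi_1$ are isolated points of $Z_n(\w_n)$, with the same multiplicities.

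On $T_x\cC^\circ=\bigcap\ker d\xi_i$, the differential of the first component of $\Phi$ is $D\Xi_t-D_\lambda G\circ d\lambda$. By \eqref{eq:G} and the definition of $U$, its smallest singular value is at least $d^{t/4}-d^{t/5}\geq1$. As $K$ is compact, $\|D\Phi(x)^{-1}\|=O(1)$. The second derivatives of $\Phi$ are $O(\rho^{-2})$ by Cauchy's estimates. Hence, on the ball of radius $2\rho^3$ about $x$,
\begin{equation}\label{eq:inj}
\|\Phi(x')-\Phi(x'')\|\geq c\,\|x'-x''\| .
\end{equation}
It follows that $x$ is the only zero of $\Phi_0$ in this ball and has multiplicity $e(x)$. It also follows that $\|\Phi_0\|\geq c\rho^{3e(x)}=e^{-O(n^{4/5})}$ on the sphere of radius $\rho^3$. On the other hand, \eqref{eq:G} gives
\[\|\Phi_1-\Phi_0\|\leq C(1+\|\w_n\|)\,e^{-n\ell'}\leq e^{-c'n}\]
for some $c'>0$. By Rouch\'e's theorem, $\Phi_1$ has exactly $e(x)$ zeros within $\rho^3$ of $x$, counted with multiplicity, and they are isolated.

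For fixed $B$ and $a$, distinct good points $x$ and $x'$ give distinct zeros. Indeed, if they shared a zero, their branches $G$ and $G'$ would agree at that point, hence on the intersection of their domains, which is connected. Then $\Phi(x')=0$, and $x'=x$ by \eqref{eq:inj}.

\medskip\noindent\emph{Counting the cycles.}
Let $(\lambda,z)$ be one of these zeros. Call $q\in\mathbb Z/n\mathbb Z$ a \emph{critical time} of $z_i$ if the Jacobian of $f_\lambda$ at $f_\lambda^q(z_i)$ has norm at most $e^{-n^{9/10}}$. Since $|\Theta_i|\leq e^{-c'n}$, there is a critical time in $[0,j)$. There is none in $[j,t)$, by compactness of $K$. There is none in $[t,n)$ either, because this interval is covered by segments of length $O(n^{4/5})$ along which the orbit is expanding.

It follows that $z_i$ has exact period $n$. It also follows that two of the cycles can coincide only if $f_\lambda^q(z_i)=z_{i'}$ for some $i\neq i'$ and $0\leq q<j$, and this is excluded near $K$.

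Let $Z_n^*$ be the set of isolated points of $Z_n(\w_n)$ which consist of $p$ distinct cycles of exact period $n$, and for which the critical times of each $z_i$ form a non-empty subset of $[0,j)$. We have shown that, for each $B$ and each $a\in B$,
\[\sum_{x^*\in Z_n^*}{\rm mult}(x^*)\,\zeta_B(x^*)\geq\sum_{x\text{ good},\ F^n(x)\in\Lambda\times\{a\}}e(x)\bigl(\zeta_B(x)-C\rho^3\bigr).\]
Integrate this with respect to $\tau_B$. By the change of variables formula, the right-hand side becomes $d^{Mn}\bigl(\int_{\rm good}\zeta_B\,dQ_{B,n}-o(1)\bigr)$. Summing over $B$ and using \eqref{eq:good}, we get
\[\liminf_{n\to\infty}d^{-Mn}\sum_{x^*\in Z_n^*}{\rm mult}(x^*)\,\varphi(x^*)\geq(I-O(\eps))\,j^p.\]

Now move each marked point $z_i$ along its cycle by $jq_i$ steps, with $0\leq q_i<\lfloor n/j\rfloor$. The position of the critical times shows that the $\lfloor n/j\rfloor^p$ sets obtained from $Z_n^*$ are pairwise disjoint. Multiplicities are preserved. Indeed, recording whole orbits embeds $Z_n(\w_n)$ in $\Lambda\times(\P^k)^{np}$, where these moves are permutations of coordinates which preserve the equations. Therefore
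\[\liminf_{n\to\infty}\int\varphi\,d\nu_n\geq\lim_{n\to\infty}\frac{\lfloor n/j\rfloor^p}{n^p}\,(I-O(\eps))\,j^p=I-O(\eps).\]
Since $\eps$ is arbitrary, Lemma \ref{lem:lower} is proved.

\section{Near infinity in parameter space}

To prove Lemma \ref{lem:upper}, we need a bound on multipliers which remains useful when the map degenerates. For $k=1$, a sharper bound is given in \cite{GOV}. Let $f$ be an endomorphism of $\P^k$ of degree $d$. Normalize its lift by $\max_{\|Z\|=1}\|\tilde f(Z)\|=1$ and set
\[H(f):=1-\log\min_{\|Z\|=1}\|\tilde f(Z)\|\geq1.\]
Since $\|Df\|\leq Ce^{H(f)}$, we have $L(f)\leq CH(f)$.

\begin{lemma}\label{lem:height}
There is $C=C(k,d)$ such that, for all $f$ and $n$,
\[d^{-kn}\sum_{f^n(z)=z}\ \sum_{i=1}^k\log^+|\rho_i(z)|\leq nL(f)+CH(f),\]
where the $\rho_i(z)$ are the eigenvalues of $Df^n(z)$ and fixed points are counted with multiplicity.
\end{lemma}

\begin{proof}
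Write $H:=H(f)$, $N:=k+1$ and $P:=\tilde f^n$. The Green function $G$ of $\tilde f$ satisfies $|G-\log\|\cdot\||\leq H$ and $G\circ P=d^nG$. Put $G^+:=\max(G,0)$ and $\tilde\mu:=(dd^cG^+)^N$. By \cite{BB1},
\[\int\log|\det DP|\,d\tilde\mu=n\,(L(f)+\log d).\]

Let $\theta$ be a smooth radial psh function on $\C^N$, equal to $\log\|Z\|$ for $\|Z\|\geq1$. Set
\[u:=d^{-n}\,\theta\circ P\quad\text{and}\quad v:=d^{-n}\,\theta\circ(P-{\rm id}).\]
We have $|\log\|P\|-d^nG|\leq H$, whence $\|Z\|\leq e^{2H}\max(1,\|P(Z)\|)^{1/2}$. So $u$ and $v$ are within $\delta:=CHd^{-n}$ of $G^+$. Moreover, the probability measures $\tilde\mu$, $\mu_u:=(dd^cu)^N$ and $\mu_v:=(dd^cv)^N$ are supported in $\{G^+\leq\delta\}$.

Let $\psi$ be psh, with $\psi\leq\Delta\log^+\|\cdot\|+O(1)$. We claim that its integrals against these three measures differ by $O(\Delta\delta)$. Replacing $\psi$ by $\max(\psi,\Delta G^+-R)$ and letting $R\to\infty$, we may assume that $\psi-\Delta G^+$ is bounded. All the currents involved then have bounded local potentials on $\P^N$. Integrating by parts there, we get
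\[\Bigl|\int(\psi-\Delta G^+)\,d(\mu_u-\tilde\mu)\Bigr|\leq2N\Delta\,\|u-G^+\|_\infty,\]
and likewise for $v$. Since $0\leq\Delta G^+\leq\Delta\delta$ on the supports, the claim follows. We apply it with $\Delta=Nd^n$, so that $\Delta\delta=O(H)$, to $\log|\det DP|$ and to
\[\Sigma:=\log\max_{0\leq r\leq N}\bigl\|\textstyle\bigwedge^rDP\bigr\| .\]

The map $P-{\rm id}$ is proper, of degree $d^{Nn}$. The direct image of $\Sigma$ by this map is psh, and the submean inequality at $0$ gives
\[d^{-Nn}\sum_{P(Z)=Z}\Sigma(Z)\leq\int\Sigma\,d\mu_v\leq\int\Sigma\,d\mu_u+CH.\]
Next, $\Sigma\leq\log|\det DP|+\frac N2\log\bigl(1+\sigma(DP)^{-2}\bigr)$. Let $\beta_0$ be the Euclidean form. On $\{\|P\|\leq1\}$ we have $\|Z\|\leq e^{2H}$. Comparing $\beta_0$ with the Fubini--Study form and using B\'ezout's theorem, we obtain
\[\int\sigma(DP)^{-2}\,d\mu_u\leq Cd^{-Nn}\int_{\|P\|\leq1}(P^*\beta_0)^{N-1}\wedge\beta_0\leq Ce^{8H}d^{-n}.\]
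By Jensen's inequality, $\int\Sigma\,d\mu_u\leq\int\log|\det DP|\,d\mu_u+CH$. Altogether,
\[d^{-Nn}\sum_{P(Z)=Z}\Sigma(Z)\leq n\,(L(f)+\log d)+CH.\]

Each fixed point $z$ of $f^n$ lifts to $d^n-1$ non-zero fixed points of $P$, with the same multiplicity. At these points the eigenvalues of $DP$ are $d^n$ and the $\rho_i(z)$, so $\Sigma\geq n\log d+\sum_i\log^+|\rho_i(z)|$. The only other fixed point of $P$ is $0$, where $\Sigma=0$. The lemma follows, because $nd^{-n}(L(f)+\log d)\leq CH$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
Embed $\Lambda$ as a closed subvariety of an affine space and put $h(\lambda):=1+\log(1+\|\lambda\|^2)$. The function $e^{H(f_\lambda)}$ is continuous and semi-algebraic, so it has polynomial growth. Thus $H(f_\lambda)\leq Ch(\lambda)$.

Let $X_n:=\{(\lambda,z)\mid f_\lambda^n(z)=z\}$, with multiplicities. It is a ramified covering of $\Lambda$. Let $E:X_n\to\C^{k+1}\setminus\{0\}$ be given by the coefficients of the characteristic polynomial of $Df_\lambda^n(z)$. The function
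\[U_n(\lambda):=\frac1{nd^{kn}}\sum_{f_\lambda^n(z)=z}\log\|E(\lambda,z)\|\]
is continuous and psh. By Lemma \ref{lem:height}, $U_n\leq L+Ch/n$.

Let $X$ be the $p$-fold fibre product of $X_n$ over $\Lambda$. In $X$, the set $Z_n(\w_n)$ is defined by equations $\langle a_i,E(\lambda,z_i)\rangle=0$ with $a_i\in\C^{k+1}\setminus\{0\}$. Isolated solutions persist, with their total multiplicity, when the $a_i$ are perturbed. So their number is at most the number of solutions for generic $a_i$. The latter is constant on a dense Zariski open set and, by Crofton's formula, equals
\[\int_X\bigwedge_{i=1}^pdd^c\log\|E(\lambda,z_i)\|=(nd^{kn})^p\int_\Lambda(dd^cU_n)^p.\]
This equality is clear outside the branch locus, where $X_n$ is a union of graphs, and neither side charges the branch locus. Hence $\nu_n(\Lambda)\leq\int(dd^cU_n)^p$.

We conclude with a classical comparison. If $u\leq v$ are continuous psh functions on $\Lambda$ and $v$ is an exhaustion, then $\int(dd^cu)^p\leq\int(dd^cv)^p$. To see it, apply Stokes' theorem to $\max(u+R,(1+\eps)v)$, then let $R\to\infty$ and $\eps\to0$.

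Since $0\leq L\leq Ch$, the comparison gives $\int(dd^c(L+h))^p\leq C\int(dd^ch)^p<\infty$. So all the mixed masses $\int\Tb^q\wedge(dd^ch)^{p-q}$ are finite. Applying it once more,
\[\nu_n(\Lambda)\leq\int_\Lambda\Bigl(\Tb+\frac Cn\,dd^ch\Bigr)^p=\int_\Lambda\Tb^p+O(1/n).\qedhere\]
\end{proof}

\end{document}
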